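\documentclass[12pt]{article}
\usepackage{fullpage, amsthm, amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{theorem}

\def\Aff{\mathbb{A}}
\def\Fp{\mathbb{F}_p}
\def\Fq{\mathbb{F}_q}
\def\Qp{\mathbb{Q}_p}
\def\Ql{\mathbb{Q}_\ell}
\def\calK{\mathcal{K}}
\def\gotho{\mathfrak{o}}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\title{Diophantine dimension of Witt vectors and untilts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $k$ be a large field (for instance, a henselian field) of transcendence
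degree $n$ over $\Fp$. We show that every complete discretely valued field with
residue field $k$ is $C_{n+2}$. Thus Artin's conjecture on forms, which fails
over $\Qp$, holds for henselian higher local fields of arithmetic schemes as
soon as the one-dimensional residue field has characteristic $p$. We obtain the
same bound for the Witt vectors over the perfect closure of
$\Fq((t_1))\cdots((t_n))$ for $n \geq 1$. We also show that all untilts of
$\Fq((t^{1/p^\infty}))$ are $C_2$. More generally, a perfectoid field is
$C_{n+1}$ if its tilt has a dense subfield of transcendence degree $n$ over
$\Fp$; this settles basic cases of a problem of Jahnke and Kartas. The proofs
rest on a congruence for Frobenius eigenvalues which takes the place of the
Chevalley--Warning theorem over truncated Witt vectors.
\end{abstract}

\section*{Introduction}

A field is said to be $C_i$ if every form of degree $d$ in more than $d^i$
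variables over it has a nontrivial zero. Finite fields are $C_1$ by the theorem
of Chevalley and Warning. If $k$ is $C_i$, then $k(t)$ is $C_{i+1}$ by work of
Tsen, Lang, and Nagata \cite{lang, nagata}, and $k((t))$ is $C_{i+1}$ by a
theorem of Greenberg \cite{greenberg}. The last result suggests that any
complete discretely valued field with residue field $k$ should be $C_{i+1}$
(see \cite{clark} for a discussion). Lang \cite{lang} proved this for $k$
algebraically closed. For $k$ finite it is Artin's conjecture, which was
disproved by Terjanian \cite{terjanian}; indeed, no finite extension of $\Qp$
is $C_i$ for any $i$ \cite{arkhipov-karatsuba, alemu}. Ax and Kochen
\cite{ax-kochen} recovered the conjecture in each degree for all but finitely
many $p$.

For fixed $p$, recent progress has come from the model theory of valued fields.
Kartas \cite{kartas-geometric} showed that maximal totally ramified extensions
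of local fields are $C_1$, and Gambardella and Kartas \cite{gambardella-kartas}
proved transfer principles for the $C_i$ property in equal characteristic.
Jahnke and Kartas observed that the tilt of a $C_i$ perfectoid field is $C_i$,
and asked whether the converse holds \cite[Problem~6.2.6]{jahnke-kartas}. For
the completed perfect closure $\Fp((t^{1/p^\infty}))$ of $\Fp((t))$, Kartas
\cite{kartas-transfer} gave a partial answer in the spirit of Ax and Kochen:
for each $d$, there is a finite extension of $\Qp$ such that the untilts
containing it satisfy the $C_2$ condition in degree $d$.

In this paper, we obtain the bounds predicted by equal characteristic, for all
$p$ and all $d$, for several classes of fields of mixed characteristic built
from finite fields. We first show that a complete discretely valued field is
$C_{n+2}$ if its residue field has transcendence degree $n$ over $\Fp$ and is
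large in the sense of Pop (Theorem~\ref{T:finite degree}). This determines
which henselian higher local fields of arithmetic schemes satisfy Artin's
conjecture (Corollary~\ref{C:higher local}). We then prove the same bound for
every perfect large residue field obtained from $\Fp$ by algebraic extensions,
completions, and $n$ simple transcendental extensions
(Theorem~\ref{T:perfect}); for instance,
$W(\Fq((t^{1/p^\infty})))[p^{-1}]$ is $C_3$. We finally prove a corresponding
bound for perfectoid fields in terms of their tilts
(Theorem~\ref{T:untilt}), which shows that every untilt of
$\Fq((t^{1/p^\infty}))$ is $C_2$.

These results depend on how the field of characteristic $p$ is constructed. We
do not solve the problem of Jahnke and Kartas for an abstract $C_i$ field, and
we do not treat the complete field $\Qp\{\{t\}\}$, whose residue field is
imperfect of infinite transcendence degree (see Remark~\ref{R:limits}).

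The Chevalley--Warning theorem says little about congruences modulo $p^j$,
because carrying produces polynomials of high degree in the Witt coordinates.
We replace it with an argument which uses only the \emph{number} of these
polynomials (Theorem~\ref{T:congruence}). The solutions in $W_j[T]$ of large
degree in $T$, not too divisible by $p$, form a highly connected variety.
Evaluating $T$ at Teichm\"uller elements then shows that the variety of
constant solutions has Frobenius eigenvalues divisible by $q$ in positive
degree. The count of variables goes back to Lang \cite{lang}. Deducing the
existence of points from divisibility of eigenvalues follows Esnault
\cite{esnault}, and the passage from points on all models to points over valued
fields follows Kartas \cite{kartas-geometric} and Kuhlmann \cite{kuhlmann}.
The role of curves of large degree is similar to that in \cite{gaitsgory}.

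\section{Valued fields and large fields}

We first collect the facts about valued fields that we will need. The prime $p$
is fixed throughout. A \emph{norm} on a field $K$ means a nontrivial
nonarchimedean absolute value, and $\gotho_K$ denotes its valuation ring.

\begin{defn}
A \emph{system of type $i$} over a ring consists of $r \geq 1$ homogeneous
polynomials of a common degree $d \geq 1$ in $N > rd^i$ variables. A common
zero is \emph{primitive} if its coordinates generate the unit ideal. A field is
$C_i$ if every system of type $i$ over it has a primitive zero; this is
equivalent to the usual definition, in which $r=1$ \cite{lang, nagata}. By
expanding in a basis, one sees that an algebraic extension of a $C_i$ field is
$C_i$.
\end{defn}

\begin{theorem} \label{T:greenberg}
Let $K$ be a henselian normed field whose completion is separable over $K$
(for instance, suppose that $K$ is perfect or complete). Choose
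$\varpi \in K$ with $0 < |\varpi| < 1$. Let $X$ be a scheme of finite
presentation over $\gotho_K$. If $X(\gotho_K/\varpi^j) \neq \emptyset$ for all
$j$, then $X(\gotho_K) \neq \emptyset$.
\end{theorem}
\begin{proof}
See \cite{greenberg} for discrete norms and
\cite[Theorem~1.2]{moret-bailly} in general.
\end{proof}

\begin{cor} \label{C:greenberg}
For $K$ and $\varpi$ as in Theorem~\ref{T:greenberg}, a system of forms over
$\gotho_K$ has a primitive zero if it has one modulo each $\varpi^j$. In
particular, this holds if for each $j$ it is congruent modulo $\varpi^j$ to a
system having a nontrivial zero in $K$.
\end{cor}

\begin{defn}
A field $k$ is \emph{large} if it satisfies the following conditions, which are
equivalent \cite{pop}.
\begin{enumerate}
\item[(a)]
On a smooth connected $k$-scheme with a $k$-point, the $k$-points are Zariski
dense.
\item[(b)]
A $k$-scheme of finite type with a $k((s))$-point has a $k$-point.
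\end{enumerate}
A field which is henselian for a nontrivial valuation is large. For $F$ a
perfect field of characteristic $p$, we put
\[
F^\natural = \bigcup_{n \geq 0} F((s^{1/p^n})), \qquad K_F = W(F)[p^{-1}].
\]
The field $F^\natural$ is perfect and large.
\end{defn}

\begin{theorem} \label{T:temkin}
Let $V$ be a perfect valuation ring containing a perfect field $L$ of
characteristic $p$. Then each finite subset of $V$ lies in a smooth
$L$-subalgebra of $V$.
\end{theorem}
\begin{proof}
Apply Temkin's inseparable local uniformization theorem
\cite[Theorem~1.3.2]{temkin} to the subalgebra generated by the subset. The
purely inseparable extension it requires is contained in $\Frac V$.
\end{proof}

The following is a form of \cite[Theorem~17]{kuhlmann}.

\begin{lemma} \label{L:place}
Let $L$ be a field of characteristic $p$, let $V$ be a valuation ring
containing $L$, and let $V \to k$ be a homomorphism of $L$-algebras to a
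perfect large field. Then any $L$-scheme of finite type with a point over
$\Frac V$ has a point over $k$.
\end{lemma}
\begin{proof}
Since $k$ is perfect, we may replace $L$ and $V$ by their perfect closures. By
Theorem~\ref{T:temkin}, the given point is defined over $R[h^{-1}]$ for some
smooth $L$-subalgebra $R$ of $V$ and some nonzero $h \in R$. The map $R \to k$
defines a $k$-point of the smooth scheme $\Spec(R \otimes_L k)$. The component
through this point dominates $\Spec R$ by flatness, so $h$ does not vanish
identically on it. As $k$ is large, this component has a $k$-point at which
$h \neq 0$. This gives an $L$-algebra homomorphism $R[h^{-1}] \to k$.
\end{proof}

\section{Frobenius eigenvalues}
\label{sec:eigenvalues}

We next prove three lemmas on the cohomology of varieties over finite fields.
These varieties will be neither smooth nor proper, and we use ordinary
cohomology rather than cohomology with compact supports.

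\begin{hypothesis}
Throughout \S\ref{sec:eigenvalues} and \S\ref{sec:truncated}, schemes are
separated and of finite type over a finite field $\Fq$ of characteristic $p$.
Fix a prime $\ell \neq p$. Cohomology is taken after base change to
$\overline{\mathbb{F}}_q$, with coefficients in $\Ql$ unless others are shown,
and \emph{eigenvalue} means eigenvalue of the geometric Frobenius $\Frob$.
\end{hypothesis}

\begin{defn}
For $\calK \in D^b_c(X,\Ql)$, put
\[
\Lambda(X,\calK) = \sum_i (-1)^i \Tr(\Frob, H^i(X,\calK)).
\]
We say that $\calK$ is \emph{integral} if for each closed point $x \in X$, the
eigenvalues of the geometric Frobenius at $x$ on the stalks of the cohomology
sheaves of $\calK$ are algebraic integers. An eigenvalue is \emph{divisible by
$q$} if it is $q$ times an algebraic integer.
\end{defn}

\begin{lemma} \label{L:trace}
If $X(\Fq^\natural) = \emptyset$, then $\Lambda(X,\calK) = 0$ for all
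$\calK \in D^b_c(X,\Ql)$.
\end{lemma}
\begin{proof}
For $\iota: Z \to X$ a closed immersion with complement $Y$, we have
\[
\Lambda(X,\calK) = \Lambda(Z, \iota^! \calK) + \Lambda(Y,\calK).
\]
By noetherian induction, it suffices to find a nonempty open subscheme $Y$ with
$\Lambda(Y,\calK) = 0$. We may thus take $X$ to be integral, with function
field $M$.

Suppose that every projective model of $M$ has an $\Fq$-point. The sets of such
points form a cofiltered system of nonempty finite sets, so we can choose the
points compatibly. The union of their local rings is a valuation ring of $M$
with residue field $\Fq$. Then $X(\Fq^\natural) \neq \emptyset$ by
Lemma~\ref{L:place}, a contradiction.

Hence some projective model $\overline{X}$ has no $\Fq$-point. Choose a
nonempty open subscheme $Y$ of $X$ with an open immersion
$\jmath: Y \to \overline{X}$. Then
$\Lambda(Y,\calK) = \Lambda(\overline{X}, R\jmath_* \calK) = 0$ by
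Grothendieck's trace formula.
\end{proof}

\begin{theorem} \label{T:integral}
For any morphism $h$, the functor $Rh_*$ carries integral complexes to integral
complexes. The same is true of $\iota^!$ for any immersion $\iota$.
\end{theorem}
\begin{proof}
The first statement is Deligne's integrality theorem \cite{deligne}; see
\cite[\S 4]{illusie} or \cite{zheng} for the form which does not assume
resolution of singularities. The second follows from the first by the
localization triangle.
\end{proof}

\begin{lemma} \label{L:finite fibres}
Let $Z$ be a closed subscheme of $S \times \Aff^1$ with finite fibres over $S$.
Then all eigenvalues on $H^i_Z(S \times \Aff^1)$ are divisible by $q$, for all
$i$.
\end{lemma}
\begin{proof}
Stratify $S$ so that for each stratum $\iota: S' \to S$, with reduced inverse
image $Z'$ in $Z$, the map $g: Z' \to S'$ is a universal homeomorphism followed
by a finite \'etale morphism. This is possible by spreading out from generic
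points. Let $\kappa: Z' \to S \times \Aff^1$ be the immersion. The complex
$R\Gamma_Z(S \times \Aff^1)$ is a successive extension of the complexes
$R\Gamma(Z', \kappa^! \Ql)$.

The projection $\pr: S \times \Aff^1 \to S$ is smooth of relative dimension
$1$, so $\Ql = \pr^! \Ql(-1)[-2]$. Since $\pr \circ \kappa = \iota \circ g$ and
$g^! = g^*$, we obtain
\[
\kappa^! \Ql = g^* \iota^! \Ql(-1)[-2].
\]
By Theorem~\ref{T:integral}, $R\Gamma(Z', g^* \iota^! \Ql)$ is integral. The
twist multiplies its eigenvalues by $q$.
\end{proof}

\begin{lemma} \label{L:lefschetz}
Let $S$ be a closed subscheme of $\Aff^b$ defined by $c$ equations, and let $D$
be a closed subscheme of $S$ of dimension at most $\delta$. Then
$H^i(S) \to H^i(S \setminus D)$ is bijective for $i < b-c-\delta-1$.
\end{lemma}
\begin{proof}
If $\iota$ is the inclusion of the zero locus of a single function, then
$\iota^*[-1]$ preserves the perverse category ${}^pD^{\geq 0}$, as a
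consequence of Artin's vanishing theorem \cite[Corollaire~4.1.10]{bbd}. Hence
$\Ql[b-c] \in {}^pD^{\geq 0}(S)$. Its exceptional inverse image on $D$ lies in
${}^pD^{\geq 0}(D)$, so it has no cohomology sheaves in degrees less than
$-\delta$. Thus $H^i_D(S) = 0$ for $i < b-c-\delta$, which proves the claim.
\end{proof}

\section{Forms over truncated Witt vectors}
\label{sec:truncated}

We now prove our substitute for the Chevalley--Warning theorem. Let $W_j$ be
the ring scheme over $\Fq$ of Witt vectors of length $j$; as a scheme it is
$\Aff^j$. Let $[\cdot]: \Aff^1 \to W_j$ be the Teichm\"uller map.

\begin{hypothesis} \label{H:system}
Let $f$ be a system of $r$ forms of degree $d \geq 1$ in $N$ variables over
$W(\Fq)$. Choose integers $1 \leq a \leq j$ such that
\begin{equation} \label{eq:count}
Na > rdj.
\end{equation}
Let $U$ be the locally closed subscheme of $W_j^N$ consisting of the zeroes of
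$f$ whose image in $W_a^N$ is nonzero.
\end{hypothesis}

\begin{theorem} \label{T:congruence}
Under Hypothesis~\ref{H:system}, we have $H^0(U) = \Ql$, and for $i > 0$ all
eigenvalues on $H^i(U)$ are divisible by $q$.
\end{theorem}
\begin{proof}
For $m \geq 0$, let $S$ be the scheme whose points over an $\Fq$-algebra $R$
are the polynomials
\[
u(T) = u_0 + u_1 T + \cdots + u_m T^m \qquad (u_l \in W_j(R)^N)
\]
with $f(u(T)) = 0$ in $W_j(R)[T]^r$. It is cut out of an affine space of
dimension $Nj(m+1)$ by $rj(dm+1)$ equations. The morphism
$S \times \Aff^1 \to S$ given by $(u,\tau) \mapsto [\tau]u$ is the identity for
$\tau = 1$ and is constant for $\tau = 0$, so $S$ has the cohomology of a
point.

Let $D \subseteq S$ be the locus where all of the $u_l$ vanish in $W_a^N$, and
put $S^\circ = S \setminus D$. We have $\dim D \leq N(j-a)(m+1)$. By
Lemma~\ref{L:lefschetz}, $S^\circ$ has the cohomology of a point in degrees
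less than
\[
Na(m+1) - rj(dm+1) - 1.
\]
By \eqref{eq:count}, this quantity tends to infinity with $m$. Given
$i \geq 0$, choose $m$ so that it exceeds $i$. In particular, $S^\circ$ is
nonempty.

Let $Z \subseteq S^\circ \times \Aff^1$ be the locus of pairs $(u,\tau)$ for
which $u([\tau])$ vanishes in $W_a^N$, and let $Y$ be its complement. We claim
that $Z$ has finite fibres over $S^\circ$. For $u$ a geometric point of
$S^\circ$, let $p^b$ be the highest power of $p$ dividing all of the $u_l$, so
that $b < a$. The reduction of $p^{-b} u(T)$ modulo $p$ is a nonzero vector of
polynomials, and it vanishes at $\tau$ whenever $(u,\tau) \in Z$. This proves
the claim, and shows that $Y$ is nonempty.

The morphism $Y \to U$ given by $(u,\tau) \mapsto u([\tau])$ has a section,
which sends $x$ to the pair consisting of the constant polynomial $x$ and
$\tau = 0$. Hence $U$ is nonempty and $H^i(U)$ injects into $H^i(Y)$. Now
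consider the exact sequence
\[
H^i(S^\circ) = H^i(S^\circ \times \Aff^1) \to H^i(Y) \to
H^{i+1}_Z(S^\circ \times \Aff^1).
\]
The eigenvalues on the last term are divisible by $q$ by
Lemma~\ref{L:finite fibres}. If $i > 0$, the first term vanishes and we are
done. If $i = 0$, the eigenvalues on $H^0(Y)$ are roots of unity, so the second
map is zero. Then $H^0(Y) = \Ql$, and so $H^0(U) = \Ql$.
\end{proof}

\begin{cor} \label{C:finite field}
Every system of type $2$ over $W(\Fq)$ has a primitive zero in
$W(\Fq^\natural)$.
\end{cor}
\begin{proof}
Let $f$ consist of $r$ forms of degree $d$ in $N > rd^2$ variables. Given
$j \geq 1$, put $a = \lfloor rdj/N \rfloor + 1$; then
Hypothesis~\ref{H:system} holds. By Theorem~\ref{T:congruence},
$\Lambda(U,\Ql) - 1$ is divisible by $q$, so $\Lambda(U,\Ql) \neq 0$. By
Lemma~\ref{L:trace}, $U$ has a point over $\Fq^\natural$. Lift this point to
$W(\Fq^\natural)^N$ and write it as $p^b x$ with $x$ primitive. Then
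$b \leq rdj/N$ and $p^{db} f(x) \equiv 0 \pmod{p^j}$. Since
\[
j - db \geq j(1 - rd^2/N)
\]
tends to infinity with $j$, we may conclude by Corollary~\ref{C:greenberg}.
\end{proof}

\begin{remark}
Theorem~\ref{T:congruence} does not count the points of $U(\Fq)$, since $U$ is
not proper. In Terjanian's example, with $a$ chosen as above, this set is empty
for all large $j$. The points which account for $\Lambda(U,\Ql)$ then lie on
the boundary, and one needs a large field to move them into $U$.
\end{remark}

\section{Specialization}
\label{sec:specialization}

Corollary~\ref{C:finite field} produces zeroes involving an auxiliary variable
$s$. In this section, we combine it with the counting argument of Tsen and Lang
and then eliminate $s$. This variable serves all steps of the count at once, so
it does not increase the number of variables required.

\begin{defn}
A perfect field $F$ of characteristic $p$ \emph{satisfies $Q_i$} if every
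system of type $i$ over $W(F)$ has a primitive zero in $W(F^\natural)$. By
Corollary~\ref{C:finite field}, finite fields satisfy $Q_2$.
\end{defn}

\begin{hypothesis} \label{H:target}
Throughout \S\ref{sec:specialization}, let $F$ be a perfect field of
characteristic $p$, and put $\Omega = W(F^\natural)[p^{-1}]$. Let $K$ be a
complete normed extension of $K_F$ satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] The norm is discrete, and the residue field $k$ is large.
\item[(b)] The norm is not discrete.
\end{enumerate}
\end{hypothesis}

\begin{lemma} \label{L:specialize}
Any affine $K_F$-scheme of finite type with an $\Omega$-point has a $K$-point.
\end{lemma}
\begin{proof}
After rescaling, the scheme is defined by a tuple $g$ of polynomials over
$W(F)$ having a zero $x$ with coordinates in $W(F^\natural)$. Fix $j \geq 1$.

In case (a), the first $j$ Witt coordinates of the entries of $x$ generate an
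$F$-subalgebra $R$ of some $F((s^{1/p^n}))$, and $g$ has a zero in $W_j(R)$.
The field $k^{p^j}$ is large and contains $F$, so it receives an $F$-algebra
homomorphism from $R$. Thus $g$ has a zero in $W_j(k^{p^j})$. Let $\pi$ be a
uniformizer of $K$. The $j$-th ghost component induces a ring homomorphism
\[
W_j(k^{p^j}) \to \gotho_K/\pi^j, \qquad
(c_0^{p^j}, \dots, c_{j-1}^{p^j}) \mapsto
\sum_{l=0}^{j-1} p^l \tilde{c}_l^{\,p^{j-l}},
\]
where $\tilde{c}_l \in \gotho_K$ is any lift of $c_l \in k$. This map preserves
Teichm\"uller lifts of elements of $F$, so it is $W(F)$-linear. Hence $g$ has a
zero modulo $\pi^j$ for every $j$, and Theorem~\ref{T:greenberg} applies.

In case (b), sending $y$ to $[s^{1/p^n}]$ defines a homomorphism
$W_j(F)((y)) \to W_j(F^\natural)$. It is injective because every ideal of the
source is generated by a power of $p$. The images increase with $n$, and their
union surjects onto $F^\natural$, so it equals $W_j(F^\natural)$. We can thus
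find a tuple $x'$ with entries in $W(F)[[y]][y^{-1}]$ such that $g(x')$ is
divisible by $p^j$. Choose $M > 0$ so that $y^M x'$ and $y^M p^{-j} g(x')$ have
entries in $W(F)[[y]]$. Since the norm on $K$ is not discrete, there exists
$\eta \in K$ with $|p| \leq |\eta|^M < 1$. Then $x'(\eta)$ has entries in
$p^{-1} \gotho_K$, and $g(x'(\eta))$ has entries in $p^{j-1} \gotho_K$. As $j$
is arbitrary, we may apply Theorem~\ref{T:greenberg} to the polynomials
$p^c g(X/p)$, where $c$ bounds the degrees in $g$.
\end{proof}

\begin{theorem} \label{T:transfer}
Suppose that $F$ satisfies $Q_i$. Let $f$ be a system of type $i+e$ over $K$
whose coefficients generate an extension of $K_F$ of transcendence degree at
most $e$. Then $f$ has a nontrivial zero in $K$.
\end{theorem}
\begin{proof}
Let $f$ consist of $r$ forms of degree $d$ in $N$ variables. Let $E$ be the
field generated over $K_F$ by the coefficients, and let $X$ be the projective
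$E$-scheme defined by $f$. After decreasing $e$, we may assume that $E$ has
finite degree $h$ over a rational function field $K_F(x_1,\dots,x_e)$.

A finite extension of $K_F$ within $\Omega$ has ramification index $1$ and
residue field $F$, so it is trivial. Thus $\Omega$ is a regular extension of
$K_F$. In particular, $E \otimes_{K_F} \Omega$ is a domain, and a basis of $E$
over $K_F(x_1,\dots,x_e)$ is also a basis of
$E' = \Frac(E \otimes_{K_F} \Omega)$ over $\Omega(x_1,\dots,x_e)$.

By expanding in this basis and clearing denominators, we convert $f$ into $rh$
forms in $Nh$ variables whose coefficients are polynomials over $K_F$, say of
degree at most $c$ in each $x_l$. For the variables, substitute polynomials of
degree at most $m$ in each $x_l$ with undetermined coefficients. This gives
$rh(dm+c+1)^e$ forms of degree $d$ in $Nh(m+1)^e$ variables over $K_F$. Since
$N > rd^{i+e}$, this system is of type $i$ for $m$ large, so it has a
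nontrivial zero in $\Omega$. Hence $X(E') \neq \emptyset$.

This point is defined over $\Frac(E \otimes_{K_F} R)$ for some finitely
generated $K_F$-subalgebra $R$ of $\Omega$, which we may take to be smooth. The
variety $Y = \Spec R$ is geometrically integral, and we obtain a rational map
from $Y_K$ to $X_K$. By Lemma~\ref{L:specialize}, $Y(K) \neq \emptyset$. As
$Y_K$ is smooth and $X_K$ is proper, the Lang--Nishimura lemma \cite{nishimura}
gives $X(K) \neq \emptyset$.
\end{proof}

\section{Discretely valued fields}

To apply Theorem~\ref{T:transfer} to an arbitrary system, we must approximate
its coefficients within a field of small transcendence degree. By a \emph{Cohen
field}, we mean a complete discretely valued field of characteristic $0$ with
uniformizer $p$. Any complete discretely valued field of mixed characteristic
is a finite extension of a Cohen field with the same residue field.

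\begin{lemma} \label{L:cohen}
Let $F$ be a perfect field satisfying $Q_i$. Let $K_1$ be a Cohen field whose
residue field $k$ is an extension of $F$ of transcendence degree at most $e$.
Let $K$ be a complete discretely valued extension of $K_1$ with large residue
field. Then every system of type $i+e$ over $K_1$ has a nontrivial zero in $K$.
\end{lemma}
\begin{proof}
The inclusion $F \to k$ lifts uniquely to $W(F) \to \gotho_{K_1}$. We may
assume that the coefficients of the system lie in $\gotho_{K_1}$. By
Theorem~\ref{T:transfer} and Corollary~\ref{C:greenberg}, it suffices to show
that for each $j$, they are congruent modulo $p^j$ to elements of a subfield of
transcendence degree at most $e$ over $K_F$.

A $p$-basis $B$ of $k$ is algebraically independent over $F$, hence finite.
Choose lifts of its elements to $\gotho_{K_1}$. Since the monomials in $B$ span
$k$ over $k^{p^j}$, each coefficient is congruent modulo $p^j$ to a finite sum
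of terms $p^l \mu y^{p^j}$, where $\mu$ is a monomial in these lifts and
$y \in \gotho_{K_1}$. The class of $y^{p^j}$ modulo $p^j$ depends only on the
image of $y$ in $k$.

Let $k_1$ be the subfield of $k$ generated over $F$ by $B$ and the images of
the finitely many $y$ which occur. The set $B$ is $p$-independent in $k_1$, so
it extends to a $p$-basis of $k_1$, which is a separating transcendence basis
over $F$. Lift the new elements to $\gotho_{K_1}$, and let $E$ be the algebraic
closure in $K_1$ of the field generated over $K_F$ by all of the lifts. By
Hensel's lemma, every element of $k_1$ lifts to $E$. We may thus replace each
$y$ by an element of $E$.
\end{proof}

\begin{cor} \label{C:Q}
Let $F$ be a perfect field satisfying $Q_i$.
\begin{enumerate}
\item[(a)]
Any perfect extension $F'$ of $F$ of transcendence degree at most $e$ satisfies
$Q_{i+e}$.
\item[(b)]
If $F$ is large, then $K_F$ is $C_i$.
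\end{enumerate}
\end{cor}
\begin{proof}
For (a), apply Lemma~\ref{L:cohen} with $K_1 = K_{F'}$ and
$K = K_{(F')^\natural}$. For (b), take $K_1 = K = K_F$.
\end{proof}

\begin{theorem} \label{T:finite degree}
Let $k$ be a large field of transcendence degree at most $n$ over $\Fp$. Then
every complete discretely valued field with residue field $k$ is $C_{n+2}$.
\end{theorem}
\begin{proof}
In equal characteristic, this is Greenberg's theorem \cite{greenberg}. In mixed
characteristic, it suffices to treat a Cohen field $K$. Apply
Lemma~\ref{L:cohen} with $F = \Fp$, $i = 2$, $e = n$, and $K_1 = K$.
\end{proof}

\begin{cor} \label{C:higher local}
Let $k_0$ be a finite field of characteristic $p$, and for $l = 1,\dots,n$ let
$k_l$ be a henselian discretely valued field with residue field $k_{l-1}$.
Suppose that $k_n$ has characteristic $0$. Let $m$ be the largest index for
which $k_m$ has characteristic $p$, and suppose that $k_m$ has transcendence
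degree $m$ over $\Fp$.
\begin{enumerate}
\item[(a)] If $m \geq 1$, then $k_n$ is $C_{n+1}$.
\item[(b)] If $m = 0$, then $k_n$ is not $C_i$ for any $i$.
\end{enumerate}
\end{cor}
The condition on the transcendence degree holds when $k_n$ is a henselization
of the function field of an $n$-dimensional arithmetic scheme along a complete
flag of subschemes.
\begin{proof}
If $m \geq 1$, then $k_m$ is large. By Theorem~\ref{T:finite degree}, the
completion of $k_{m+1}$ is $C_{m+2}$; by Corollary~\ref{C:greenberg}, so is
$k_{m+1}$. For $l > m+1$, the completion of $k_l$ is isomorphic to
$k_{l-1}((t))$, so (a) follows by induction from Greenberg's theorem and
Corollary~\ref{C:greenberg}.

If $m = 0$ and $k_n$ is $C_i$, then so is $k_1$, as one sees by lifting systems
and reducing primitive zeroes. By Corollary~\ref{C:greenberg}, the completion
of $k_1$ is also $C_i$. This is a finite extension of $\Qp$, contradicting
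\cite{alemu}.
\end{proof}

We next allow completions in the construction of the residue field. The use of
an ultrapower in the following argument is modeled on \cite{jahnke-kartas}.

\begin{lemma} \label{L:dense}
Let $F'$ be a perfect henselian normed field of characteristic $p$, and let $F$
be a dense perfect subfield. If $F$ satisfies $Q_i$, then so does $F'$.
\end{lemma}
\begin{proof}
By Corollary~\ref{C:Q}(a), we may replace $F$ by its algebraic closure in $F'$.
Then $F$ is henselian, so $K_F$ is $C_i$ by Corollary~\ref{C:Q}(b). Fix $j$,
and fix $r,d,N$ with $N > rd^i$. Let $B$ be the affine space over $\Fp$
parametrizing systems of $r$ forms of degree $d$ in $N$ variables over $W_j$.
Let $P \to B$ be the scheme of their primitive zeroes. Then $P(F) \to B(F)$ is
surjective. By Corollary~\ref{C:greenberg}, it suffices to check that
$P(F') \to B(F')$ is surjective.

Let $F^*$ be the ultrapower of $F$ for a nonprincipal ultrafilter on the
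positive integers; then $P(F^*) \to B(F^*)$ is surjective. The classes of
bounded sequences form a valuation ring $V$ of $F^*$. Its residue field $k$
consists of the bounded sequences modulo those tending to $0$ along the
ultrafilter, so $k$ is perfect and contains $F'$. The ring $V$ strictly
contains the ultrapower of $\gotho_F$, which is a henselian valuation ring.
Consequently, $V$ is henselian, and $k$ is henselian for a nontrivial
valuation. In particular, $k$ is large.

Given $b \in B(F')$, let $L \subseteq F'$ be the field generated by its
coordinates, and let $P_b$ be the fibre over $b$, viewed as an $L$-scheme. By
lifting a separating transcendence basis and using Hensel's lemma, we can lift
the inclusion $L \to k$ to a homomorphism $L \to V$. For this embedding,
$P_b(F^*) \neq \emptyset$. By Lemma~\ref{L:place}, $P_b(k) \neq \emptyset$.

Choose an affine open subscheme of $P_b$ containing a $k$-point, and embed it
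in an affine space. The point is represented by a bounded sequence of tuples in
$F$, on which the defining equations tend to $0$ along the ultrafilter. After
rescaling the coordinates and the equations, Theorem~\ref{T:greenberg} provides
an $F'$-point.
\end{proof}

\begin{defn} \label{D:level}
A field has \emph{level at most $n$} if it can be obtained from $\Fp$ by
finitely many operations of the following kinds, at most $n$ of which are of
kind (c).
\begin{enumerate}
\item[(a)] Passing to an algebraic extension, possibly of infinite degree.
\item[(b)] Completing with respect to a norm.
\item[(c)] Adjoining one transcendental element.
\end{enumerate}
For example, $\Fq((t_1))\cdots((t_n))$ and its perfect closure have level at
most $n$. A field of level at most $n$ is $C_{n+1}$, by the theorems of
Chevalley--Warning and Tsen--Lang together with Corollary~\ref{C:greenberg}.
\end{defn}

\begin{theorem} \label{T:perfect}
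Let $k$ be a field of level at most $n$.
\begin{enumerate}
\item[(a)]
The perfect closure $k^{\perf}$ satisfies $Q_{n+2}$.
\item[(b)]
If $k$ is perfect and large, then every finite extension of $W(k)[p^{-1}]$ is
$C_{n+2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We prove (a) by induction on the number of operations, starting from
Corollary~\ref{C:finite field}. Algebraic and transcendental extensions are
covered by Corollary~\ref{C:Q}(a). For a completion $\widehat{F}$ of a field
$F$, apply Lemma~\ref{L:dense} to the dense subfield $F^{\perf}$ of
$(\widehat{F})^{\perf}$. Part (b) then follows from Corollary~\ref{C:Q}(b).
\end{proof}

\begin{remark} \label{R:sharp}
For $k$ the perfect closure of $\Fq((t_1))\cdots((t_n))$ with $n \geq 1$, the
bound in Theorem~\ref{T:perfect}(b) is optimal. Take $d > 1$ prime to $p$, and
let $\nu$ be the norm form of the unramified extension of $W(\Fq)$ of degree
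$d$. The sum of the forms $p^{a_0} [t_1]^{a_1} \cdots [t_n]^{a_n} \nu$ over
$0 \leq a_l < d$, taken in disjoint sets of variables, has $d^{n+2}$ variables
and no nontrivial zero. The same construction shows that
Corollary~\ref{C:higher local}(a) is optimal.
\end{remark}

\begin{remark} \label{R:limits}
Largeness cannot be dropped from Theorem~\ref{T:finite degree} or
Theorem~\ref{T:perfect}(b), because of the case of finite fields. We do not
know whether it is enough for $k$ to be infinite, even for $k = \Fp(t)$.

Let $K = \Qp\{\{t\}\}$ be the Cohen field with residue field $\Fp((t))$. By
Theorem~\ref{T:perfect} and Corollary~\ref{C:greenberg}, the union of the
fields $K(t^{1/p^m})$ is $C_3$. We do not know whether $K$ itself is $C_3$. The
obstacle is that Lemma~\ref{L:dense} relies on Lemma~\ref{L:place}, whose proof
requires the large field to be perfect.
\end{remark}

\section{Perfectoid fields}

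We conclude by considering untilts. Here the expected exponent is the same as
that of the tilt, one less than for the Witt vectors. We gain this by moving
the untilt slightly, so that its defining equation becomes an algebraic
relation among the coefficients of the system. Continuity of untilts also plays
a role in \cite{kartas-transfer, rss}.

\begin{defn}
Let $C$ be a perfect complete normed field of characteristic $p$, with residue
field $\kappa$. An element $\xi \in W(\gotho_C)$ is \emph{distinguished} if it
is nonzero modulo $p$ and its image in $W(\kappa)$ generates the ideal $(p)$.
\end{defn}

\begin{theorem} \label{T:tilting}
For $\xi$ distinguished, $W(\gotho_C)/(\xi)$ is the valuation ring of a
complete normed field of characteristic $0$ with the same value group as $C$.
The fields obtained in this way are exactly the perfectoid fields of
characteristic $0$ with tilt $C$.
\end{theorem}
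\begin{proof}
See \cite[Lemma~5.5 and Theorem~5.11]{kedlaya-witt} for the norm on the
quotient, and \cite[\S 3.5]{kedlaya-liu} for the correspondence.
\end{proof}

\begin{theorem} \label{T:untilt}
Let $K$ be a perfectoid field with tilt $C$. Suppose that $C$ contains a
subfield $F$ of level at most $n$ on which the absolute value is trivial, and a
dense subfield $M \supseteq F$ of transcendence degree $e$ over $F$. Then $K$
is $C_{n+e+1}$.
\end{theorem}
\begin{proof}
The field $C$ has level at most $n+e$, so we may assume that $K$ has
characteristic $0$. We may also replace $F$ and $M$ by their perfect closures.
Then $F$ satisfies $Q_{n+2}$ by Theorem~\ref{T:perfect}(a). Since the absolute
value on $M$ is nontrivial, we have $e \geq 1$.

Write $\gotho_K = W(\gotho_C)/(\xi)$ with $\xi$ distinguished, and put
$I = (p,\xi)$. Given a system of type $n+e+1$ over $\gotho_K$, lift it to a
system $f$ over $W(\gotho_C)$. Fix $j \geq 2$. By Corollary~\ref{C:greenberg},
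it suffices to find a primitive zero of $f$ in
\[
\gotho_K/p^j = W(\gotho_C)/((\xi) + I^j).
\]

We first approximate $\xi$ and $f$. By the Teichm\"uller expansion, each
element of $W(\gotho_C)$ is congruent modulo $I^j$ to a sum
\begin{equation} \label{eq:approximate}
\sum_{l=0}^{j-1} p^l y_l^{p^j} \qquad (y_l \in W(\gotho_C)).
\end{equation}
As $p \in I$, the class of this sum modulo $I^j$ depends only on the classes of
the $y_l$ modulo $I$. Write $\xi$ and the coefficients of $f$ in this way. The
ring $W(\gotho_C)/I$ is the quotient of $\gotho_C$ by a nonzero ideal, so
$\gotho_M$ surjects onto it. By Theorem~\ref{T:temkin}, there is a smooth
$F$-subalgebra $R$ of $\gotho_M$ whose image contains the classes of all of the
$y_l$ which occur.

After inverting an element of $R$ which is a unit in $\gotho_M$, we may assume
that $R$ is standard smooth, of dimension at most $e$. Lift its presentation to
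obtain a standard smooth $W(F)$-algebra $\tilde{R}$ of the same relative
dimension. By smoothness and $p$-adic completeness, the inclusion
$R \to \gotho_C$ lifts to a $W(F)$-algebra homomorphism
$\tilde{R} \to W(\gotho_C)$. Let $A$ be its image. Then $A[p^{-1}]$ is a
finitely generated $K_F$-algebra and a domain of dimension at most $e$.
Replacing each $y_l$ in \eqref{eq:approximate} by an element of $A$ in the same
class modulo $I$, we obtain $\xi' \in A$ and a system $f'$ over $A$ with
\[
\xi' \equiv \xi, \qquad f' \equiv f \pmod{I^j}.
\]

Since $j \geq 2$, the element $\xi'$ is again distinguished, and $(p,\xi') = I$
by Nakayama's lemma. Let $K'$ be the field attached to $\xi'$ by
Theorem~\ref{T:tilting}. It is a complete normed extension of $K_F$ whose norm
is not discrete, and
\[
\gotho_{K'}/p^j = W(\gotho_C)/((\xi') + I^j) = \gotho_K/p^j.
\]
The map $A[p^{-1}] \to K'$ kills the nonzero element $\xi'$, so its image
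generates a field of transcendence degree at most $e-1$ over $K_F$. The system
$f'$ is of type $(n+2) + (e-1)$. By Theorem~\ref{T:transfer}, it has a
primitive zero in $\gotho_{K'}$. Reducing modulo $p^j$ gives the desired zero
of $f$.
\end{proof}

\begin{cor}
Every perfectoid field with tilt $\Fq((t^{1/p^\infty}))$ is $C_2$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{T:untilt} with $F = \Fq$ and $M = \Fq(t)^{\perf}$.
\end{proof}

\end{document}
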